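\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ent}{Ent}

\title[Gaussian rounding does not decrease entropy]{Gaussian rounding does not decrease entropy and optimal approximation of Ising and Potts free energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies the Shannon entropy of the Gaussian roundings used in semidefinite programming.
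We prove that rounding the correlation matrix of any distribution on $\{1,\dots,q\}^n$ produces a distribution with at least as much entropy. This holds for the roundings of Goemans--Williamson and Frieze--Jerrum, and for every other balanced Gaussian rounding.
The two entropies are separated by an explicit concave function of the Cholesky pivots of the matrix.
Using this function in the Gibbs variational principle, we obtain a convex program whose value lies between $\log Z(\beta)$ and $\log Z(\beta/\alpha)$ at every inverse temperature $\beta$. Here $\alpha$ is the Goemans--Williamson or Frieze--Jerrum ratio for antiferromagnets, $2/\pi$ for positive semidefinite couplings, and the inverse of Grothendieck's constant for bipartite couplings.
For the three classes of Ising models these ratios match the known hardness results, which answers a question of Li and Risteski for these classes.
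\end{abstract}

\maketitle

\section{Introduction}
The maximum of a quadratic function $f$ on the discrete cube is hard to compute, but its approximability is well understood.
In the main cases, the best possible algorithm solves a semidefinite program, samples a Gaussian vector whose covariance is the solution, and rounds it coordinate by coordinate.
Much less is known about the free energy $\log\sum_x e^{\beta f(x)}$.
By the Gibbs variational principle, this is the maximum of mean energy plus entropy over all probability distributions, and the entropy is not a function of the pair correlations.

Li and Risteski \cite{LR} asked for the best worst-case approximation of the free energy, with no assumption on the strength of the interactions.
They also posed the underlying \emph{approximate maximum entropy} problem: given the pair correlations of a distribution, sample efficiently from a distribution with similar correlations and with entropy comparable to the largest possible one.
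Their solution loses a constant factor in the entropy, and a further factor in the correlations.
For the antiferromagnetic Ising model, which is the exponential family of Max-Cut, their approximation ratio is $1/2$, against $0.878\ldots$ for the ground state.
We show that none of these losses is necessary.

\subsection*{The results}
Let $\mu$ be a distribution on $\{-1,1\}^n$ with second moment matrix $C$, and let $G$ be a centered Gaussian vector with covariance $C$.
The simplest case of our main inequality is
\begin{equation}\label{eq intro}
H\big(\operatorname{sign}G_1,\dots,\operatorname{sign}G_n\big)\ \ge\ H(\mu).
\end{equation}
The proof reveals the coordinates one at a time.
Let $d_j$ be the mean square error of the best linear prediction of the $j$-th coordinate from the previous ones.
This number depends only on $C$, being its $j$-th Cholesky pivot.
Under $\mu$, it is an upper bound on the conditional variance, so it bounds the conditional entropy from above.
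For $G$, it is exactly the conditional variance, so Gaussian isoperimetry bounds the conditional entropy of the sign from below.
It turns out that a single concave function of $d_j$ fits between the two bounds, for spins with any number $q$ of states.

The main results are the following:
\begin{enumerate}
\item For every $q\ge2$, there is an explicit concave functional $S$ such that $H(\mu)\le S(C)\le H(\nu)$ whenever $C$ is the correlation matrix of $\mu$ and $\nu$ is a balanced Gaussian rounding of $C$ (Theorem \ref{theorem entropy}).
\item Replacing the entropy by $S$ in the Gibbs principle gives a convex program with value $U(\beta)$ such that
$$
\log Z(\beta)\ \le\ U(\beta)\ \le\ \log Z(\beta/\alpha),
$$
where $\alpha$ is the approximation ratio of the ground state problem (Theorem \ref{theorem free energy}). For bipartite Ising models, this is a form of Grothendieck's inequality at positive temperature, with the same constant.
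\item The program is solvable in deterministic polynomial time, and it approximates $\log Z(\beta)$ with ratio $\alpha$. A better ratio would give a better algorithm for the ground state (Theorem \ref{theorem algorithm}).
\end{enumerate}

\subsection*{Related literature}

\subsubsection*{Approximate maximum entropy}
Bethge and Berens \cite{BB} observed empirically that the sign of a Gaussian vector has nearly maximal entropy.
The closest work to ours is \cite{LR}. It shows that, for $t\ge3^{-1/2}$, the sign of a Gaussian vector with covariance $C+tI$ has entropy at least $\frac n{25}\frac{(3^{1/4}\sqrt t-1)^2}{\sqrt3\,t}$.
The added noise divides the input correlations by $1+t$, and the bound never exceeds $n/25$.
Inequality \eqref{eq intro} needs no added noise and has no loss.
The information that a Boolean function of a Gaussian vector shares with a noisy copy of that vector was studied by means of Gaussian rearrangement in \cite{KOW}. Our lower bound on the conditional entropy belongs to the same circle of ideas.

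\subsubsection*{Approximation of the free energy}
The relaxations of \cite{LR} replace the entropy by a constant. They approximate the free energy within a factor $2$ for the Max-Cut family, $50$ for ferromagnets and $O(\log\chi)$ for graphs of chromatic number $\chi$.
Additive guarantees for dense interactions are given in \cite{Ris,JKR}, and ratios depending on the graph in \cite{CS}.
Far more accurate algorithms exist for ferromagnets: see \cite{JS} for the Ising model without field, and the recent \cite{LY} for all log-supermodular weights.
Antiferromagnets have no such algorithms, since their free energy is hard to approximate within some constant ratio \cite{SS}.

Other concave upper bounds on the entropy include the log-determinant bound \cite{WJ}, the quantum entropy bound \cite{BeB} and conditional entropy decompositions \cite{GJ}.
Our functional uses the chain rule as in \cite{GJ}, and only a positive semidefinite moment matrix as in \cite{WJ,BeB}. Its new feature is that it is also a lower bound on the entropy of the rounding.

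\subsubsection*{Ground states}
The approximation ratios used below are those of \cite{GW} for Max-Cut, \cite{FJ,dKPW} for Max-$q$-Cut, \cite{Nes} for positive semidefinite forms, \cite{AN} for bipartite forms and \cite{CW,AMMN} for general graphs.
In the last two cases we use Krivine's preprocessing \cite{Kri}. Combining it with a coloring of the graph is an idea of \cite{BOV}, and reaching Grothendieck's constant by a Gaussian projection of high dimension is an idea of \cite{NR}.

\subsection*{Outline of the paper}
Section \ref{section results} defines the functional $S$ and states two intermediate bounds and the main theorems.
Section \ref{section propositions} proves the two bounds, and Section \ref{section theorems} proves the theorems.
Section \ref{section examples} contains examples.
An inequality for probability vectors is proved in Appendix \ref{appendix}.

\subsection*{General notation}
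Logarithms are natural and $H$ is the Shannon entropy.
We write $[q]:=\{1,\dots,q\}$, and $\Delta_q$ for the set of probability vectors on $[q]$.
The Euclidean norm is $|\cdot|$.
A \emph{correlation matrix} is a positive semidefinite matrix with unit diagonal.
The entrywise product of matrices is $A\circ B$, entrywise powers are $A^{\circ m}$, and $A^{\circ0}$ is the matrix of ones. By Schur's product theorem, entrywise products of correlation matrices are correlation matrices.
The standard Gaussian measure on $\R^k$ is $\gamma_k$. For $\rho\in[0,1]$ we set
$$
T_\rho g(z):=\int g\big(\rho z+\sqrt{1-\rho^2}\,w\big)\,d\gamma_k(w),
$$
and for $g\ge0$ we set $\Ent(g):=\int g\log g\,d\gamma_k-\int g\,d\gamma_k\,\log\int g\,d\gamma_k$.

\section{Problem formulation and main results}\label{section results}

\subsection{Spin systems and their correlation matrices}
Fix $q\ge2$, and take unit vectors $s_1,\dots,s_q\in\R^{q-1}$ with $\langle s_a,s_b\rangle=-1/(q-1)$ for $a\ne b$.
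For $q=2$ we identify the two states with $\pm1$.
If $X$ has law $\mu$ on $[q]^n$, its correlation matrix is
$$
C(\mu)_{ij}:=\E\langle s_{X_i},s_{X_j}\rangle=\frac{q\,\P[X_i=X_j]-1}{q-1}.
$$
It belongs to the compact convex set $\mathcal E_q$ of $n\times n$ correlation matrices with all entries at least $-1/(q-1)$.

We consider energies of the following form, together with their affine extensions to $\mathcal E_q$:
$$
f(x)=c_0+\sum_{i<j}J_{ij}\langle s_{x_i},s_{x_j}\rangle,
\qquad
\hat f(C):=c_0+\sum_{i<j}J_{ij}C_{ij}.
$$
Thus $\E_\mu f=\hat f(C(\mu))$.
For $\beta\ge0$, the partition function $Z(\beta):=\sum_xe^{\beta f(x)}$ satisfies the Gibbs variational principle
\begin{equation}\label{eq Gibbs}
\log Z(\beta)=\max_\mu\big\{\beta\,\E_\mu f+H(\mu)\big\}.
\end{equation}

\subsection{Gaussian roundings}
A measurable map $\varphi:\R^k\to\Delta_q$ is called \emph{balanced} if $\int\varphi\,d\gamma_k=(1/q,\dots,1/q)$.

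\begin{definition}\label{def rounding}
Let $C$ be a correlation matrix. Choose a correlation matrix $\Gamma$ and balanced maps $\varphi_1,\dots,\varphi_n:\R^k\to\Delta_q$.
Let $G_1,\dots,G_n\in\R^k$ be the rows of a matrix whose $k$ columns are independent centered Gaussian vectors with covariance $C\circ\Gamma$.
Given this matrix, draw $X_1,\dots,X_n$ independently, with $X_j$ of law $\varphi_j(G_j)$.
The law of $X$, and any finite mixture of such laws, is called a \emph{Gaussian rounding} of $C$.
\end{definition}

The Frieze--Jerrum rounding is the case in which $\Gamma$ is the matrix of ones, $k=q$, and $X_j$ is the index of the largest coordinate of $G_j$.
For $q=2$ it has the same law as the hyperplane rounding in \eqref{eq intro}.

\subsection{Cholesky pivots and an entropy functional}
The $j$-th \emph{pivot} of a correlation matrix $C$ is
$$
d_j(C):=\inf\big\{v^\top Cv\ :\ v\in\R^n,\ v_j=1,\ v_i=0\text{ for }i>j\big\}\in[0,1].
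$$
As an infimum of linear functions, it is concave and upper semicontinuous in $C$. Note that $d_1(C)=1$.
Define the constants
$$
\lambda_2:=\frac12,\qquad
\lambda_q:=\frac{(q-1)^2\log(q-1)}{q(q-2)}\quad(q\ge3),\qquad
\kappa_q:=\lambda_q(\log q-\lambda_q),\qquad
\bar d_q:=\frac{\kappa_q}{\lambda_q^2}.
$$
For $p\in\Delta_q$, set $\delta(p):=\frac q{q-1}(1-|p|^2)\in[0,1]$.
The next lemma is proved in Appendix \ref{appendix}.

\begin{lemma}\label{lemma simplex}
For every $q\ge2$, the following statements hold:
\begin{enumerate}
\item\label{item constants} $0<\bar d_q<1$ and $\kappa_q\le\frac{8\log^22}{\pi^2}\big(1-\frac1q\big)^2$;
\item\label{item upper} $H(p)\le\lambda\,\delta(p)+\kappa_q/\lambda$ for all $p\in\Delta_q$ and $\lambda\ge\lambda_q$;
\item\label{item lower} $H(p)\ge2\log2\,(1-|p|^2)$ for all $p\in\Delta_q$.
\end{enumerate}
\end{lemma}

For $d\in[0,1]$, set
\begin{equation}\label{eq psi}
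\psi_q(d):=\inf_{\lambda\ge\lambda_q}\Big\{\lambda d+\frac{\kappa_q}\lambda\Big\}
=\begin{cases}2\sqrt{\kappa_qd},& d\le\bar d_q,\\[2pt] \log q-\lambda_q(1-d),& d\ge\bar d_q.\end{cases}
\end{equation}
This function is continuous, concave and increasing, with $\psi_q(0)=0$ and $\psi_q(1)=\log q$.
Our substitute for the entropy is
$$
S(C):=\sum_{j=1}^n\psi_q\big(d_j(C)\big).
$$
It is concave and upper semicontinuous, and $\log q\le S(C)\le n\log q$.
The following two bounds are proved in Section \ref{section propositions}.

\begin{proposition}[Upper bound for spins]\label{proposition upper}
If $X$ has law $\mu$ on $[q]^n$, then for every $j$
$$
H(X_j\,|\,X_1,\dots,X_{j-1})\le\psi_q\big(d_j(C(\mu))\big).
$$
\end{proposition}

\begin{proposition}[Lower bound for rounded Gaussians]\label{proposition lower}
If $\varphi:\R^k\to\Delta_q$ is balanced, then for every $d\in[0,1]$
$$
h_\varphi(d):=\int H\big(T_{\sqrt{1-d}}\,\varphi(z)\big)\,d\gamma_k(z)\ \ge\ \psi_q(d).
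$$
\end{proposition}

\subsection{Main results: entropy, free energy and complexity}

\subsubsection{The entropy of a rounding}

\begin{theorem}\label{theorem entropy}
Let $q\ge2$ and $n\ge1$.
\begin{enumerate}
\item Every law $\mu$ on $[q]^n$ satisfies $H(\mu)\le S(C(\mu))$.
\item Every Gaussian rounding $\nu$ of a correlation matrix $C$ satisfies $H(\nu)\ge S(C)$.
\end{enumerate}
In particular, every Gaussian rounding of $C(\mu)$ has entropy at least $H(\mu)$.
\end{theorem}

\subsubsection{A convex program for the free energy}
Define
\begin{equation}\label{eq program}
U(\beta):=\max_{C\in\mathcal E_q}\big\{\beta\hat f(C)+S(C)\big\}.
\end{equation}
Let $P_q(t)$ be the probability that the Frieze--Jerrum rounding gives different states to two sites with correlation $t$.
The Frieze--Jerrum ratio is
$$
\alpha_q:=\inf_{-1/(q-1)\le t<1}\ \frac{P_q(t)}{(1-1/q)(1-t)}.
$$
The Goemans--Williamson ratio is $\alpha_2=0.878\ldots$, and $\alpha_3=0.836\ldots$ (see \cite{GW,FJ,dKPW}).
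We write $K_G$ for the real Grothendieck constant.

\begin{assumption}\label{assumption}
The energy $f$ and the number $\alpha\in(0,1)$ are as in one of the following cases:
\begin{enumerate}
\item[(a)] (Antiferromagnets) $q\ge2$, $f(x)=\sum_{i<j}w_{ij}\one_{\{x_i\ne x_j\}}$ with $w_{ij}\ge0$, and $\alpha=\alpha_q$;
\item[(b)] (Positive semidefinite couplings) $q=2$, $f(x)=x^\top Ax$ with $A\succeq0$, and $\alpha=2/\pi$;
\item[(c)] (Bipartite couplings) $q=2$, $f(x)=\sum_{ij\in E}J_{ij}x_ix_j$ with real $J_{ij}$ on the edges of a bipartite graph, and $\alpha=1/K_G$;
\item[(d)] (General couplings) $q=2$, $f(x)=\sum_{ij\in E}J_{ij}x_ix_j$ with real $J_{ij}$ on the edges of a $\chi$-colorable graph, $\chi\ge2$, and $\alpha=1/(8\log(2\chi))$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{theorem free energy}
Under Assumption \ref{assumption}, for every $\beta\ge0$,
\begin{equation}\label{eq sandwich}
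\log Z(\beta)\le U(\beta)\le\log Z(\beta/\alpha)
\end{equation}
and
\begin{equation}\label{eq ratio}
\alpha\,U(\beta)+(1-\alpha)\log q\le\log Z(\beta).
\end{equation}
\end{theorem}

\subsubsection{Algorithms and optimality}
We say that an algorithm approximates a quantity $Q>0$ \emph{with ratio} $\alpha$ if it returns a number $V$ such that $\alpha V\le Q\le V$.

\begin{theorem}\label{theorem algorithm}
Fix $q\ge2$, and let the energy and $\beta$ be given by rational numbers.
\begin{enumerate}
\item\label{item solve} A matrix $C\in\mathcal E_q$ with $\beta\hat f(C)+S(C)\ge U(\beta)-\varepsilon$ can be computed deterministically, in time polynomial in the input size and in $\log(1/\varepsilon)$.
Under Assumption \ref{assumption}, $\log Z(\beta)$ can be approximated with ratio $\alpha$ in deterministic polynomial time.
\item\label{item sample} In cases (a) and (b), the Frieze--Jerrum rounding $\nu$ of this matrix satisfies
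$$
\beta\,\E_\nu f+H(\nu)\ \ge\ \alpha\beta\,\E_\mu f+H(\mu)-\varepsilon\qquad\text{for every law $\mu$ on }[q]^n,
$$
provided that the matrix is computed at inverse temperature $\alpha\beta$ in place of $\beta$.
\item\label{item hard} In each of the cases (a), (b) and (c), suppose that $\log Z(\beta)$ can be approximated in polynomial time with ratio $\alpha'$ for one fixed $\beta>0$. Then $\max f$ can be approximated in polynomial time with any ratio less than $\alpha'$.
In case (a), the implication also holds with both problems restricted to simple unweighted graphs.
\end{enumerate}
\end{theorem}

\subsubsection{Some remarks}

\begin{remark}[Optimality of the ratios]
Approximating Max-Cut with a ratio larger than $\alpha_2$ is NP-hard under the Unique Games Conjecture \cite{KKMO,MOO}. The preprint \cite{OAI} proves this without the conjecture, for simple unweighted graphs.
In case (b), beating the ratio $2/\pi$ for $\max f$ is NP-hard \cite{BRS}. In case (c), beating $1/K_G$ is NP-hard under the Unique Games Conjecture \cite{RS}.
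By Theorem \ref{theorem algorithm}, under the same hypotheses, $\alpha_2$, $2/\pi$ and $1/K_G$ are the optimal ratios for the free energy at every fixed $\beta>0$.
For $q\ge3$, our ratio is optimal whenever $\alpha_q$ is optimal for Max-$q$-Cut; see \cite{Hei} for $q=3$.
\end{remark}

\begin{remark}[The error is a change of temperature]
The estimate \eqref{eq sandwich} says that $U(\beta)$ is the exact free energy at some inverse temperature between $\beta$ and $\beta/\alpha$.
In particular, the error is at most $(1/\alpha-1)\beta\max f$, however large $n$ is.
An approximation ratio alone would allow an error of order $n$ even at $\beta=0$.
\end{remark}

\begin{remark}[What is not settled]
In case (d), the order $\log\chi$ is the one obtained in \cite{LR}, and what is new is \eqref{eq sandwich}. We do not determine the optimal ratio in this case.
Also, the roundings of Definition \ref{def rounding} have uniform marginals, and we do not treat Potts models with external fields.
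\end{remark}

\section{Proofs of Propositions \ref{proposition upper} and \ref{proposition lower}}\label{section propositions}

\subsection{Proof of Proposition \ref{proposition upper}}
Let $p$ be the conditional law of $X_j$ given $X_1,\dots,X_{j-1}$, and set $b:=\sum_ap_as_a$.
Then $b$ is the conditional mean of $s_{X_j}$, and
$$
|b|^2=\frac{q|p|^2-1}{q-1}=1-\delta(p).
$$
Take $v$ as in the definition of $d_j$.
The conditional mean is the best predictor in mean square, so
$$
v^\top C(\mu)v=\E\Big|s_{X_j}+\sum_{i<j}v_is_{X_i}\Big|^2\ \ge\ \E|s_{X_j}-b|^2=\E\big[1-|b|^2\big]=\E\,\delta(p).
$$
Hence $\E\,\delta(p)\le d_j(C(\mu))$.
By Claim \ref{item upper} in Lemma \ref{lemma simplex}, for every $\lambda\ge\lambda_q$,
$$
H(X_j\,|\,X_1,\dots,X_{j-1})=\E\,H(p)\le\lambda\,d_j(C(\mu))+\kappa_q/\lambda.
$$
It remains to take the infimum over $\lambda$. \qed

\subsection{Proof of Proposition \ref{proposition lower}}
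We use two classical facts.
The first is Borell's theorem (see \cite{Bor} or Section 11.3 in \cite{OD}). Let $g:\R^k\to[0,1]$, let $s\in[0,1]$, and let $(\xi,\xi')$ be standard normal variables with correlation $s$. Then
\begin{equation}\label{eq Borell}
\int g\,T_sg\,d\gamma_k\le\P[\xi\le t,\ \xi'\le t],\qquad\text{where }\ \P[\xi\le t]=\int g\,d\gamma_k.
\end{equation}
The second is the decay of entropy that follows from the Gaussian logarithmic Sobolev inequality (see Sections 5.2 and 5.5 in \cite{BGL}). For bounded $g\ge0$ and $\rho\in[0,1]$,
\begin{equation}\label{eq decay}
\Ent(T_\rho g)\le\rho^2\Ent(g).
\end{equation}
Write $\varphi^1,\dots,\varphi^q$ for the components of $\varphi$. The proof has two steps.

\smallbreak\noindent
\emph{Step 1.} We show that $h_\varphi(d)\ge2\sqrt{\kappa_qd}$ for all $d\in[0,1]$.

Choose $t$ with $\P[\xi\le t]=1/q$. For $\theta\in[0,\pi/2]$, let $\Lambda(\theta):=\P[\xi\le t<\xi']$ when the correlation is $\cos\theta$.
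The derivative of $\P[\xi\le t,\xi'\le t]$ with respect to the correlation is the joint density at $(t,t)$. Therefore
$$
\Lambda'(\theta)=\frac1{2\pi}\exp\Big(-\frac{t^2}{1+\cos\theta}\Big),
$$
and $\Lambda$ is concave.
Since $\Lambda(0)=0$ and $\Lambda(\pi/2)=\frac1q(1-\frac1q)$, we obtain
\begin{equation}\label{eq Lambda}
q\,\Lambda(\theta)\ge\Big(1-\frac1q\Big)\frac{2\theta}\pi.
\end{equation}
Now take $\theta:=\arccos(1-d)$, so that $\theta\ge\sqrt{2d}$, and set $p:=T_{\sqrt{1-d}}\,\varphi$.
By the symmetry and the semigroup property of $T$, and by \eqref{eq Borell},
$$
\int|p|^2d\gamma_k=\sum_{a=1}^q\int\varphi^a\,T_{1-d}\,\varphi^a\,d\gamma_k\le1-q\,\Lambda(\theta).
$$
Combining this with Claim \ref{item lower} in Lemma \ref{lemma simplex} and with \eqref{eq Lambda} gives
$$
h_\varphi(d)\ge2\log2\cdot q\,\Lambda(\theta)\ge\frac{4\sqrt2\log2}\pi\Big(1-\frac1q\Big)\sqrt d.
$$
By Claim \ref{item constants} in the same lemma, the right-hand side is at least $2\sqrt{\kappa_qd}$.
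In view of \eqref{eq psi}, this proves the proposition for $d\le\bar d_q$.

\smallbreak\noindent
\emph{Step 2.} Let $d\ge\bar d_q$.
Since $\varphi$ is balanced, we have
$$
\log q-h_\varphi(d)=\sum_{a=1}^q\Ent\big(T_{\sqrt{1-d}}\,\varphi^a\big).
$$
Apply \eqref{eq decay} to $g=T_{\sqrt{1-\bar d_q}}\,\varphi^a$ with $\rho^2=(1-d)/(1-\bar d_q)$, and then use Step 1 at the point $\bar d_q$. This yields
$$
\log q-h_\varphi(d)\le\frac{1-d}{1-\bar d_q}\big(\log q-h_\varphi(\bar d_q)\big)
\le\frac{1-d}{1-\bar d_q}\big(\log q-\psi_q(\bar d_q)\big)=\lambda_q(1-d).
$$
Thus $h_\varphi(d)\ge\psi_q(d)$. \qed

\section{Proofs of Theorems \ref{theorem entropy}, \ref{theorem free energy} and \ref{theorem algorithm}}\label{section theorems}

\subsection{Proof of Theorem \ref{theorem entropy}}
The first claim follows from Proposition \ref{proposition upper} and the chain rule.
For the second claim, by concavity of the entropy, it is enough to consider a single choice of $\Gamma,\varphi_1,\dots,\varphi_n$.

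\smallbreak\noindent
\emph{Step 1.} We check that $d_j(C\circ\Gamma)\ge d_j(C)$, as in the usual proof of Oppenheim's inequality.
Let $C_{[j]}$ be the leading $j\times j$ block of $C$, and let $e_j$ be the last coordinate vector of $\R^j$.
By homogeneity, $d_j(C)$ is the largest $d$ such that $C_{[j]}-d\,e_je_j^\top\succeq0$.
Taking the entrywise product with $\Gamma_{[j]}$ preserves this inequality and leaves $e_je_j^\top$ unchanged. The claim follows.

\smallbreak\noindent
\emph{Step 2.} Fix $j$ and put $d:=d_j(C\circ\Gamma)$.
For Gaussian vectors the best linear predictor is the conditional mean. Hence, given $G_1,\dots,G_{j-1}$, the vector $G_j$ is Gaussian with covariance $dI$, and its conditional mean is a centered Gaussian vector with covariance $(1-d)I$.
So the conditional law of $X_j$ is distributed as $T_{\sqrt{1-d}}\,\varphi_j(z)$ with $z$ of law $\gamma_k$.
Moreover, $X_j$ is conditionally independent of $X_1,\dots,X_{j-1}$ given $G_1,\dots,G_{j-1}$.
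By Proposition \ref{proposition lower} and Step 1,
$$
H(X_j\,|\,X_1,\dots,X_{j-1})\ge H(X_j\,|\,G_1,\dots,G_{j-1})=h_{\varphi_j}(d)\ge\psi_q(d)\ge\psi_q\big(d_j(C)\big).
$$
Summing over $j$ gives $H(\nu)\ge S(C)$. \qed

\subsection{Proof of Theorem \ref{theorem free energy}}
The bound $\log Z(\beta)\le U(\beta)$ follows from \eqref{eq Gibbs} and the first claim of Theorem \ref{theorem entropy}.
For the other bounds, we shall prove that every $C\in\mathcal E_q$ satisfies
\begin{equation}\label{eq energy}
\sup\big\{\E_\nu f\ :\ \nu\text{ is a Gaussian rounding of }C\big\}\ \ge\ \alpha\hat f(C).
\end{equation}
Together with \eqref{eq Gibbs} and the second claim of Theorem \ref{theorem entropy}, this gives
$$
\log Z(\beta')\ge\alpha\beta'\hat f(C)+S(C)\qquad\text{for all }\beta'\ge0.
$$
Let $C$ attain $U(\beta)$. The choice $\beta'=\beta/\alpha$ proves \eqref{eq sandwich}. The choice $\beta'=\beta$, with $S(C)\ge\log q$, proves \eqref{eq ratio}.
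So it remains to establish \eqref{eq energy}.

\subsubsection{Cases (a) and (b)}
We use the Frieze--Jerrum rounding.
In case (a), we have $\one_{\{x_i\ne x_j\}}=(1-1/q)(1-\langle s_{x_i},s_{x_j}\rangle)$, and \eqref{eq energy} holds edge by edge by the definition of $\alpha_q$.
In case (b), we have $\E[X_iX_j]=\frac2\pi\arcsin C_{ij}$.
The Taylor coefficients of $\arcsin t-t$ are nonnegative, so the matrix with entries $\arcsin C_{ij}-C_{ij}$ is positive semidefinite.
Since $A\succeq0$, we get $\E_\nu f\ge\frac2\pi\hat f(C)$, as in \cite{Nes}.

\subsubsection{A preliminary lemma}
In the remaining cases the couplings have both signs, so the output correlations must be proportional to those of $C$.
The next lemma puts Krivine's preprocessing in the form required by Definition \ref{def rounding}.

\begin{lemma}\label{lemma Krivine}
Let $E$ be the edge set of a $\chi$-colorable graph on $[n]$, with $\chi\ge2$, and let $r(t)=\sum_{m\ge2}r_mt^m$ with $r_m\ge0$.
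Suppose that $0<c<\rho\le1$ satisfy
$$
r(\rho)\le\rho-c,\qquad r'(\rho)<1,\qquad c+(\chi-1)(\rho-c)\le1.
$$
Then, for every correlation matrix $C$, there is a correlation matrix $\Gamma$ such that $C':=C\circ\Gamma$ satisfies $C'_{ij}+r(C'_{ij})=c\,C_{ij}$ for all $ij\in E$.
\end{lemma}

\begin{proof}
Consider the Banach algebra of real power series $z(t)=\sum_{m\ge1}z_mt^m$, with norm $\sum_m|z_m|$.
The map $z\mapsto-r(ct+z)$ sends the closed ball of radius $\rho-c$ into itself, and has Lipschitz constant at most $r'(\rho)<1$ on it.
Let $z$ be its fixed point. Then $y(t):=ct+z(t)$ satisfies $y(t)+r(y(t))=ct$ for $|t|\le1$.

Fix a proper coloring with $\chi$ colors. Let $\Gamma_0$ have entries $1$ for pairs of equal color and $-1/(\chi-1)$ for the other pairs; this is a correlation matrix.
Write $z_m^\pm$ for the positive and negative parts of $z_m$, and set
$$
\Gamma:=c\,C^{\circ0}+\sum_{m\ge1}z_m^+\,C^{\circ(m-1)}+(\chi-1)\sum_{m\ge1}z_m^-\,\Gamma_0\circ C^{\circ(m-1)}+wI,
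$$
where $w$ makes the coefficients sum to one.
The last hypothesis gives $w\ge0$, so $\Gamma$ is a correlation matrix.
On an edge we have $(\Gamma_0)_{ij}=-1/(\chi-1)$, and hence $C_{ij}\Gamma_{ij}=y(C_{ij})$.
\end{proof}

We also recall the Hermite expansion (see Section 11.2 in \cite{OD}).
Let $g$ be a square integrable, possibly vector valued, function on $\R^k$, and let $a_m$ be the squared norm of its component of degree $m$.
If $G,G'$ are standard Gaussian vectors with correlation $t$, then
\begin{equation}\label{eq Hermite}
\E\langle g(G),g(G')\rangle=\sum_{m\ge0}a_mt^m.
\end{equation}

\subsubsection{Case (c)}
Fix $c\in(0,1)$ and $\rho:=(1+c)/2$. Let $\eta>0$ be small and $k$ large.
Choose a finite set $N=-N$ of unit vectors in $\R^k$ such that $\max_{u\in N}\langle u,x\rangle\ge(1-\eta)|x|$ for all $x$.
Let $g(x)\in N$ be the maximizer. It is unique almost everywhere, and $g$ is odd.
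In \eqref{eq Hermite} we then have $a_0=0$ and $\sum_ma_m=1$.
By the Cauchy--Schwarz inequality,
$$
a_1\ge\frac{(\E\langle g(G),G\rangle)^2}k\ge(1-\eta)^2\,\frac{(\E|G|)^2}k.
$$
So $a_1$ can be made arbitrarily close to $1$.
When it is close enough, the series with coefficients $r_m:=a_m/a_1$ satisfies the hypotheses of Lemma \ref{lemma Krivine} with $\chi=2$, because $\sup_mm\rho^{m-1}<\infty$.
Let $\Gamma$ be given by that lemma.

Grothendieck's inequality, in its dual form, states that $1/K_G$ times a matrix of inner products of unit vectors is a convex combination of rank one sign matrices.
Apply it to one representative of each pair $\pm u$ in $N$, and extend the signs to odd functions.
This gives random odd functions $\sigma,\tau:N\to\{-1,1\}$ such that
$$
\E[\sigma(u)\tau(v)]=\langle u,v\rangle/K_G\qquad\text{for all }u,v\in N.
$$
Draw $(\sigma,\tau)$ independently of the Gaussian vectors. Set $X_i:=\sigma(g(G_i))$ on one side of the graph and $X_j:=\tau(g(G_j))$ on the other.
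Odd maps are balanced, so this is a Gaussian rounding of $C$.
For $ij\in E$, by \eqref{eq Hermite} and Lemma \ref{lemma Krivine},
$$
\E[X_iX_j]=\frac{a_1}{K_G}\big(C'_{ij}+r(C'_{ij})\big)=\frac{a_1c}{K_G}\,C_{ij}.
$$
Thus $\E_\nu f=a_1c\,\hat f(C)/K_G$. Letting $a_1\to1$ and then $c\to1$ proves \eqref{eq energy}.

\subsubsection{Case (d)}
Take $k=1$ and $L:=\sqrt{2\log(2\chi)}$, and let $g(x)$ be $x/L$ truncated to $[-1,1]$.
Given the Gaussian vector, let $X_i\in\{-1,1\}$ have mean $g(G_i)$. This map is balanced.
For a standard normal variable $\xi$, set $P:=\P[|\xi|\le L]$, so that $P\ge1-e^{-L^2/2}=1-\frac1{2\chi}$.
The coefficients in \eqref{eq Hermite} satisfy
$$
a_0=0,\qquad a_1=(\E g'(\xi))^2=P^2/L^2,\qquad\sum_mm\,a_m=\E\,g'(\xi)^2=P/L^2.
$$
With $r_m:=a_m/a_1$, it follows that $\sum_{m\ge2}m\,r_m=1/P-1\le1/(2\chi-1)$.
Hence Lemma \ref{lemma Krivine} applies with $c=\frac12$ and $\rho=\frac12+\frac1{2(\chi-1)}$, and the resulting rounding has $\E_\nu f=\frac{a_1}2\hat f(C)$.
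Since $P\ge3/4$, we have
$$
\frac{a_1}2\ge\frac9{64\log(2\chi)}\ge\alpha.
$$
This proves \eqref{eq energy} if $\hat f(C)\ge0$.
If $\hat f(C)<0$, take $\Gamma=I$, which gives $\E_\nu f=0$. \qed

\subsection{Proof of Theorem \ref{theorem algorithm}}
\subsubsection{Proof of Claim \ref{item solve}}
Use the entries above the diagonal as coordinates, and consider the convex body
$$
K:=\{(C,t)\ :\ C\in\mathcal E_q,\ -1\le t\le S(C)\}.
$$
It contains the ball of radius $1/(2nq)$ around $(I,-1/2)$, and its diameter is $O(n\log q)$.
For rational $C$, Gaussian elimination decides whether $C\in\mathcal E_q$ and computes the pivots exactly. The function $\psi_q$ can be evaluated to any precision.
So $K$ has a polynomial-time weak membership oracle.
By the ellipsoid method (see Section 4.3 in \cite{GLS}), the affine function $\beta\hat f(C)+t$ can be weakly maximized over $K$ in polynomial time.
Moving the output slightly towards $(I,-1/2)$ makes it feasible.

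We obtain in this way a number $V$ with $U(\beta)\le V\le U(\beta)+\varepsilon$.
Take $\varepsilon\le(1-\alpha)\log q$; a constant depending only on $q$ will do.
Then \eqref{eq sandwich} and \eqref{eq ratio} give $\alpha V\le\log Z(\beta)\le V$.

\subsubsection{Proof of Claim \ref{item sample}}
Let $C$ be $\varepsilon$-optimal for $U(\alpha\beta)$. Such a matrix is found by running the algorithm on a close enough rational approximation of $\alpha\beta$.
In cases (a) and (b), we have shown that the Frieze--Jerrum rounding satisfies $\E_\nu f\ge\alpha\hat f(C)$.
By Theorem \ref{theorem entropy} and \eqref{eq sandwich},
$$
\beta\,\E_\nu f+H(\nu)\ge\alpha\beta\hat f(C)+S(C)\ge U(\alpha\beta)-\varepsilon\ge\log Z(\alpha\beta)-\varepsilon,
$$
and the claim follows from \eqref{eq Gibbs}.

\subsubsection{Proof of Claim \ref{item hard}}
We may assume that $f\ne0$ has integer values, so that $M:=\max f\ge1$. In case (c) this uses that $f$ has mean zero.
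Fix $\varepsilon>0$ and set $R:=\lceil n\log q/(\varepsilon\beta)\rceil$.
The energy $Rf$ belongs to the same class, and its free energy lies between $\beta RM$ and $\beta RM+n\log q\le(1+\varepsilon)\beta RM$.
So $M$ can be approximated with ratio $\alpha'/(1+\varepsilon)$.

For a simple unweighted graph, replace instead each vertex by $R$ copies and each edge by a complete bipartite graph.
The maximum $q$-cut becomes $R^2M$: the upper bound follows by selecting a random copy of each vertex.
The free energy lies between $\beta R^2M$ and $\beta R^2M+nR\log q\le(1+\varepsilon)\beta R^2M$, and we conclude as before. \qed

\section{Examples}\label{section examples}

\begin{example}[Equality in Theorem \ref{theorem entropy}]
Partition $[n]$ into $m$ blocks, and let $\mu$ give independent uniform states to the blocks.
The pivot is $1$ at the first site of each block and $0$ elsewhere, and the Frieze--Jerrum rounding of $C(\mu)$ is $\mu$ itself.
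So $H(\mu)=S(C(\mu))=H(\nu)=m\log q$.
\end{example}

\begin{example}[The noisy rounding of Li and Risteski]
For $q=2$, we have $\psi_2(d)=\sqrt{(2\log2-1)d}$ for $d\le2\log2-1$, and $\psi_2(d)=\log2-(1-d)/2$ otherwise.
For $t>0$, all pivots of $(C+tI)/(1+t)$ are at least $t/(1+t)$.
Hence the sign of a Gaussian vector with covariance $C+tI$ has entropy at least $n\,\psi_2(t/(1+t))$.
This bound is linear in $n$ for every $t>0$, and it tends to the maximal value $n\log2$ as $t\to\infty$.
\end{example}

\begin{example}[Many large cuts]
Suppose that a graph has $N$ cuts of size at least $m$, and let $\mu$ be uniform on them.
The hyperplane rounding of $C(\mu)$ has expected cut size at least $\alpha_2m$ and entropy at least $\log N$.
Moreover, the program \eqref{eq program} certifies that $\log N\le U(\beta)-\beta m$ for every $\beta\ge0$.
\end{example}

\begin{example}[Ferromagnets]
Let $f(x)=\sum_{i<j}J_{ij}x_ix_j$ with $J_{ij}\ge0$.
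By Griffiths' inequality, the Gibbs measure has nonnegative correlations, so \eqref{eq program} remains an upper bound when the constraints $C_{ij}\ge0$ are added.
Since $\arcsin t\ge t$ on $[0,1]$, the proof of Theorem \ref{theorem free energy} applies to this program with $\alpha=2/\pi$.
This replaces the factor $50$ obtained by convex programming in \cite{LR} with $\pi/2$.
\end{example}

\appendix
\section{Proof of Lemma \ref{lemma simplex}}\label{appendix}
We prove the three claims in turn.

\smallbreak\noindent
\emph{Step 1.}
For $q=2$, we have $\bar d_2=2\log2-1\in(0,1)$ and
$$
\kappa_2=\frac{2\log2-1}4=0.0965\ldots<0.0973\ldots=\frac{8\log^22}{\pi^2}\cdot\frac14.
$$
Let $q\ge3$. Since $(q-1)^2=q(q-2)+1$, we can write
$$
\lambda_q=\log(q-1)+\frac{\log(q-1)}{q(q-2)}=\log(q-1)+\frac{\lambda_q}{(q-1)^2}.
$$
Put $\ell:=\log\frac q{q-1}$, so that $\frac1q\le\ell\le\frac1{\sqrt{q(q-1)}}$.
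The inequality $\log(q-1)<q-2$ gives $\lambda_q<\log(q-1)+\frac1q\le\log q$. Also $\log q<2\log(q-1)<2\lambda_q$.
Hence $\bar d_q=(\log q-\lambda_q)/\lambda_q$ belongs to $(0,1)$.
Finally, maximizing a quadratic polynomial in $\lambda_q$,
$$
\kappa_q=\lambda_q\Big(\ell-\frac{\lambda_q}{(q-1)^2}\Big)\le\frac{(q-1)^2\ell^2}4\le\frac14\Big(1-\frac1q\Big)\le\frac38\Big(1-\frac1q\Big)^2.
$$
Since $8\log^22/\pi^2=0.389\ldots>3/8$, Claim \ref{item constants} follows.

\smallbreak\noindent
\emph{Step 2.}
Set $F(\lambda):=\max_{p\in\Delta_q}\{H(p)-\lambda\delta(p)\}$. We have to show that $\lambda F(\lambda)\le\kappa_q$ for $\lambda\ge\lambda_q$.
With $b:=2\lambda q/(q-1)$, the problem is to maximize $H(p)+\frac b2|p|^2$, which is the variational problem of the Curie--Weiss--Potts model.
The value $\lambda_q$ corresponds to the critical point, $b_c=2$ for $q=2$ and $b_c=2\frac{q-1}{q-2}\log(q-1)$ for $q\ge3$. In all cases $b_c\ge2$.
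We use the following description of the maximizers, which is Theorem 2.1 in \cite{EW} for $q\ge3$.
\begin{enumerate}
\item[(i)] For $b\le b_c$, the uniform vector is a maximizer.
\item[(ii)] For $b>b_c$, every maximizer is a permutation of $\big(\frac{1+(q-1)r}q,\frac{1-r}q,\dots,\frac{1-r}q\big)$ for some $r\in[\frac{q-2}{q-1},1)$.
\end{enumerate}
For $q=2$, statement (i) follows from Pinsker's inequality, and (ii) only says that maximizers are interior points.

By (i), we have $F(\lambda_q)=\log q-\lambda_q$, that is, $\lambda_qF(\lambda_q)=\kappa_q$.
Let $\lambda>\lambda_q$, take a maximizer $p$ as in (ii), and put
$$
u:=1-p_1=\Big(1-\frac1q\Big)(1-r)\le\frac1q\le\frac12.
$$
The first order condition reads $\log(p_1/p_2)=b(p_1-p_2)=br$.
Using $-\log(1-u)\le2u\le bu$ and $\delta(p)=1-r^2$, we obtain
$$
H(p)=-\log(1-u)+u\log\frac{p_1}{p_2}\le bu(1+r)=2\lambda\,\delta(p).
$$
The function $F$ is convex, and $F'(\lambda)=-\delta(p)$ wherever it is differentiable.
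Therefore $(\lambda F)'=H(p)-2\lambda\delta(p)\le0$ almost everywhere on $(\lambda_q,\infty)$.
Since $\lambda F(\lambda)$ is locally Lipschitz, it is nonincreasing there. This proves Claim \ref{item upper}.

\smallbreak\noindent
\emph{Step 3.}
Claim \ref{item lower} is known (see \cite{HT}), and we include the short argument.
For $q=2$, it is the standard bound $H(x,1-x)\ge4\log2\cdot x(1-x)$.
For larger $q$ and $p_1<1$, let $p':=(p_2,\dots,p_q)/(1-p_1)$. Then
\begin{align*}
H(p)&=H(p_1,1-p_1)+(1-p_1)H(p'),\\
1-|p|^2&=2p_1(1-p_1)+(1-p_1)^2(1-|p'|^2),
\end{align*}
and the claim follows by induction on $q$. \qed

\end{document}
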